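# Sub-Gaussian Mean Estimation from Heavy-Tailed Data Streams Requires Quadratic Memory

Claude

*Autonomous unpublished manuscript*

**Abstract:** The mean of a heavy-tailed random vector can be estimated with Gaussian accuracy at high confidence levels, but the known estimators that do so store many vectors. Whether near-linear memory suffices has remained open. This paper shows that it does not. In dimension $d$ and at failure probability $\delta\le e^{-d}$, a one-pass estimator with the sub-Gaussian error bound needs order $d^2$ bits, even with free randomness and unlimited computation. With near-linear memory, the error is larger by a power of $d$. A marginal M-estimator, computed from deliberately partial observations, attains the quadratic bound up to the word length and trades memory for accuracy below it. The lower bound extends to several passes, and to deterministic estimation of a Gaussian mean under contamination.

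## 1. Introduction

High-dimensional measurements, such as densely sampled curves or stochastic gradients, often have heavy tails and arrive in streams that are too long to store. Let $X_1,\ldots,X_n$ be i.i.d. in $\mathbb R^d$ with mean $\mu$ and covariance $\Sigma$, and write $L=\log(1/\delta)$. Extending the univariate theory of Catoni (2012) and Devroye et al. (2016), Lugosi and Mendelson (2019) constructed an estimator such that, with probability at least $1-\delta$,

$$
|\hat\mu-\mu|\le K\sqrt{\frac{\operatorname{tr}\Sigma+\|\Sigma\|L}{n}}, \tag{1.1}
$$

where $K$ is a constant. This is the *sub-Gaussian* bound. Later studies obtained it in polynomial time (Hopkins (2020); Cherapanamjeri, Flammarion and Bartlett (2019); Depersin and Lecué (2022)), examined the constant (Gupta, Hopkins and Price (2024)), and treated other norms (Aden-Ali et al. (2026)). The estimators attaining (1.1) keep the whole sample or order $L$ group means.

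Tsai et al. (2022) studied heavy-tailed estimation under the constraint that only $O(d)$ numbers are stored, and obtained squared error of order $L\operatorname{tr}\Sigma/n$ by clipped stochastic gradient descent. The best bound we know under this constraint is due to Das et al. (2024), who refined the analysis of Catoni and Giulini (2018). For large $n$, their squared error is of order

$$
n^{-1}\Big\{\operatorname{tr}\Sigma+\sqrt{\|\Sigma\|\operatorname{tr}\Sigma}\,(L+\log\log n)\Big\}.
$$

For $\Sigma=I$ this falls short of (1.1) once $L\gg\sqrt d$. These works leave open whether some other method attains (1.1) in near-linear memory. We are not aware of any earlier lower bound that excludes it.

This gap sets two goals for the present article: (i) to decide whether sub-Gaussian estimation is possible in near-linear memory; and (ii) to find how much memory it needs at high confidence levels.

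Our estimator resembles the cross-sectional approach of Park, Chen and Simpson (2020) to partially observed functional data. They apply a bounded-score M-estimator to each marginal, using the curves that are observed there, and control the marginals uniformly through an entropy bound. We turn their missing data scheme into a design. The estimator observes only a fragment of each vector, short enough that a robust summary of all its marginals fits in memory. For the converse, we bound the effect of a memory state on one marginal of the data matrix at a time, and then show that a short state cannot constrain many marginals.

Table 1 summarizes the results. Taking $b=d$ in Theorem 1 and combining it with Theorem 2 shows that, for $L\ge d$, the memory required for (1.1) is $d^2$ up to the word length.

**Table 1.** Order of $n|\hat\mu-\mu|^2$ for $\Sigma\preceq I$, $L\ge d$ and large $n$. Logarithmic factors are omitted.

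| Result | Memory | Squared error times $n$ |
|---|---|---|
| Lugosi and Mendelson (2019) | $dL$ | at most $L$ |
| Tsai et al. (2022) | $d$ | at most $dL$ |
| Das et al. (2024) | $d$ | at most $\sqrt d\,L$ |
| Theorem 1 | $S\in[d,d^2]$ | at most $(d^2/S)^{1/2}L$ |
| Theorem 2, every estimator | $S\in[d,d^2]$ | at least $(d^2/S)^{1/5}L$ |

Several tools are borrowed. The upper bound uses directional medians over a net (see Joly, Lugosi and Oliveira (2017)), iterated clipping (as in Karimireddy, He and Jaggi (2021)), and Lepski's method of combining confidence levels (as in Devroye et al. (2016)). Cutting a stream into blocks and studying the transcript is standard in communication lower bounds; see Braverman et al. (2016). Gaussian noise inequalities were used for converses by Chakrabarti and Regev (2012) and Liu, van Handel and Verdú (2020). Outliers that cancel a moment in a hidden direction appear in Diakonikolas, Kane and Stewart (2017). Quadratic memory bounds for other learning problems are due to Raz (2016) and Sharan, Sidford and Valiant (2019). In the present problem the sample mean is optimal at constant confidence, so the memory requirement comes entirely from the confidence level.

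Section 2 defines the model and the estimator. Section 3 gives the lower bounds, and Section 4 discusses what remains open. All proofs are in the Appendix.

## 2. M-estimator for Streaming Data with Limited Memory

### 2.1 Modeling assumptions

We write $|\cdot|$ for the Euclidean norm and $C$ for universal constants. For $R\ge1$, let $\mathcal P_d(R)$ be the class of distributions on $\mathbb R^d$ with $|\mu|\le R$ and $\Sigma\preceq I$. The following conditions describe the data and a *$p$-pass, $S$-bit estimator*.

- **M1:** $X_1,\ldots,X_n$ are i.i.d. from some $P\in\mathcal P_d(R)$, and are read in this order $p$ times.
- **M2:** The estimator holds a state in $\{0,1\}^S$. On reading $X_i$, it replaces the state by a measurable function of the state and $X_i$. This function may depend on $i$ and on the pass.
- **M3:** The output $\hat\mu$ is a function of the final state. All these functions may depend on $(n,d,R,\delta)$ and on a random seed that is independent of the data.

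Neither the seed nor the computation within an update is charged. Memory is counted in bits because a single real number of unlimited precision could encode the whole sample.

**Example 1** (Median of means). Storing $O(L)$ group means takes $O(dL)$ numbers, each of logarithmic length.

**Example 2** (Stochastic gradient methods). For the objective $E|\theta-X|^2/2$, the stochastic gradient at $\theta$ is $\theta-X_i$. Clipped, normalized, momentum and coordinatewise adaptive methods, run at finite precision, are therefore one-pass estimators that store $O(d)$ numbers.

On $\mathcal P_d(R)$, the bound (1.1) implies

$$
P\Big(|\hat\mu-\mu|>K\sqrt{(d+L)/n}\Big)\le\delta. \tag{2.1}
$$

### 2.2 Marginal M-estimator on fragments

Fix an integer $1\le b\le d$. Partition the coordinates into $F=\lceil d/b\rceil$ fragments of size at most $b$, and divide the stream into $F$ consecutive periods of length $n_1=\lfloor n/F\rfloor$. During period $f$, only fragment $f$ is observed. This is a deterministic version of the fixed subinterval scheme in Example 2 of Park, Chen and Simpson (2020). Observed entries are truncated at $\pm(R+8\sqrt{nd})$ and rounded to the grid of mesh $(nd)^{-1/2}$.

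Consider a fragment $T$, with mean $\mu_T$. Let $\mathcal N$ be a $1/2$-net of the unit sphere of $\mathbb R^T$ with at most $5^b$ points. An *epoch of group size $k$* reads $64b$ consecutive groups of $k$ observations and stores their means $W_1,\ldots,W_{64b}$. It then computes the marginal M-estimators and their best linear fit,

$$
\hat m(u)\in\arg\min_{x\in\mathbb R}\sum_{j=1}^{64b}|\langle u,W_j\rangle-x|,
\qquad
Z\in\arg\min_{z\in\mathbb R^T}\max_{u\in\mathcal N}|\langle u,z\rangle-\hat m(u)|.
$$

**Lemma 1** (Uniform accuracy of the marginals). *Under M1, an epoch of group size $k\le n$ satisfies*
$$P\big(|Z-\mu_T|>28/\sqrt k\big)\le e^{-40b}.$$

Epochs are combined through the bounded score $\psi_r(x)=x\min\{1,r/|x|\}$. Put $C_1=3584$ and $j_*=\lceil\log_2(d/b)\rceil$.

**Algorithm 1** (Estimation of one fragment during its period).

1. In parallel for $j=0,\ldots,j_*$, run Steps 2 and 3 on the same observations, at level $\ell=\ell_j=2^j(b/d)(d+L)$.
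2. Set $k_0=\lfloor n_1/(512\ell)\rfloor$ and
$$k_i=\lceil4^{-i}k_0\rceil,\qquad r_i=224\cdot2^i/\sqrt{k_0},\qquad J_i=(i+1)\lceil\ell/b\rceil .$$
Let $i_*$ be the least $i\ge0$ with $r_i\ge R$, and start from $\theta=0$.
3. For the phases $i=i_*,\ldots,0$, run $J_i$ fresh epochs of group size $k_i$, with outputs $Z_1,\ldots,Z_{J_i}$, and update
$$\theta\leftarrow\theta+\frac1{J_i}\sum_{e=1}^{J_i}\psi_{2r_i}(Z_e-\theta).$$
Each summand and each new value of $\theta$ is rounded to the grid, and only the running sum is kept. Call the final value $\theta_j$.
4. Return $\theta_j$ for the least $j$ such that $|\theta_j-\theta_{j'}|\le2C_1\sqrt{\ell_{j'}/n_1}$ for all $j'>j$.

The estimator $\hat\mu_b$ is the concatenation of the $F$ outputs.

### 2.3 Accuracy and memory

Let $\Lambda=\log(3ndR)$, which is the order of the word length.

**Theorem 1** (Estimation from fragments). *Suppose $n\ge C(d/b)(d+L)\Lambda^2$. Then $\hat\mu_b$ is a deterministic one-pass estimator with*
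$$S\le C\{b^2\log(2d/b)+d\}\Lambda$$
*bits. For every $P\in\mathcal P_d(R)$, with probability at least $1-\delta$,*
$$
|\hat\mu_b-\mu|\le C\sqrt{\frac db\cdot\frac{d+L}{n}}.
$$

With $b=d$, the bound (2.1) holds with $O(d^2\Lambda)$ bits, however small $\delta$ is. For $L\ge d$, the choice $b\approx\sqrt d$ recovers the rate of Das et al. (2024), and larger fragments improve on it.

## 3. Memory Lower Bounds

### 3.1 Information in the marginals

Write $\gamma_d=N(0,I_d)$, and let $\gamma$ be the standard Gaussian law on $m\times d$ matrices. Let $\mathrm{KL}$ denote relative entropy. For $t\ge16$ and $v\in\mathbb R^d$, define

$$
G_v=(1-t^{-2})\,N(v,I)+t^{-2}N(-tv,I). \tag{3.1}
$$

The mean of $G_v$ is close to $v$. With probability about $\exp\{-N(\log t)/t\}$, however, a sample of size $N$ has a fraction $1/(1+t)$ of its points in the second component, and these cancel the mean. An estimator that stores the sample can recognize this event from the large variance along $v$. We show that an estimator with small memory cannot do so reliably enough.

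The first result concerns a single marginal.

**Lemma 2** (Random shift of one marginal). *Let $\nu$ be a probability measure with bounded density $h$ relative to $\gamma_d$. Let $Z\sim\gamma_d$ and $W\sim N(0,\rho I)$ be independent, where $\rho>0$. Then*
$$
-E_W\log E_Z\,h(Z+W)\le\rho\,\mathrm{KL}(\nu\|\gamma_d)+\frac\rho2\Big(d-\int|y|^2\,d\nu\Big)+\frac{d\rho^2}4 .
$$

We apply this to the marginals $Y^\top u$ of a block $Y$ of $m$ observations, where $u$ is determined by the positions of the outliers. These directions are isotropic, so their relative entropies can be summed.

**Lemma 3** (One block). *Let $t\ge16$, $\Delta\ge1$ and $v\sim N(0,\Delta^2I/d)$. For every Borel set $A\subset\mathbb R^{m\times d}$ with $\gamma(A)>0$,*
$$
\begin{aligned}
E_v\log\frac{\gamma(A)}{G_v^{\otimes m}(A)}\le{}&\frac{m\log t}{t}+\frac{\Delta^2t}{d}\log\frac1{\gamma(A)}+\frac{\Delta^4(m^2t^2+mt^3)}{4d}\\
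&+\frac{\Delta^2t}{2d}\Big(md-E_\gamma\big[\|Y\|_F^2\mid Y\in A\big]\Big).
\end{aligned}
$$

Thus one bit of information about a block costs only order $\Delta^2t/d$. The last term vanishes on average over the memory states, which leads to the following bound for a whole stream.

**Proposition 1** (Divergence of the final state). *Suppose*
$$t\ge16,\qquad\Delta\ge1,\qquad(\Delta t)^4\le d,\qquad pS\le d^2/(\Delta^6t^5).$$
*Consider a deterministic $p$-pass, $S$-bit algorithm that reads $N$ vectors. Let $Q_0$ and $Q_v$ be the laws of its final state when the vectors are i.i.d. from $\gamma_d$ and from $G_v$, respectively. For $v\sim N(0,\Delta^2I/d)$,*
$$
E_v\,\mathrm{KL}(Q_0\|Q_v)\le\frac{2N\log t}{t}+\frac d{t^4}.
$$

The order of the arguments matters. A bound on $\mathrm{KL}(Q_0\|Q_v)$ says that outputs typical of mean zero retain a non-negligible probability under $G_v$, and a high-confidence guarantee forbids this.

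### 3.2 Heavy-tailed streams

**Theorem 2** (Memory lower bound). *Let $16\le t\le d^{1/4}$, $L\ge d/t$ and $n\ge tL$. For every $p$-pass, $S$-bit estimator with $pS\le d^2/t^5$, there is $P\in\mathcal P_d(1)$ such that*
$$
P\left(|\hat\mu-\mu|\ge\frac1{136}\sqrt{\frac{t}{\log t}\cdot\frac Ln}\right)>\delta .
$$

There is no upper restriction on $n$, so the loss persists in arbitrarily long streams.

**Corollary 1** (Memory of sub-Gaussian estimators). *Let $K\ge1$, $\kappa=K^2(1+d/L)$ and $t=10^6\kappa\log(2\kappa)$. Suppose $t^4\le d$ and $n\ge tL$. Then every estimator satisfying (2.1) on $\mathcal P_d(1)$ has $pS>d^2/t^5$. In particular, the following hold for fixed $K$, large $d$ and $n\ge tL$.*

*(i) If $L\ge d$, then $pS\ge c(K)d^2$, where $c(K)>0$ depends only on $K$.*

*(ii) If $L=d^\alpha$ with $4/5<\alpha\le1$, then $pS\ge d^{5\alpha-3-o(1)}$, which is superlinear.*

Part (i) and Theorem 1 determine the one-pass memory requirement up to the factor $\Lambda$, for every sufficiently large constant $K$.

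**Remark 1.** If $pS\le d^{1+o(1)}$, we may take $t=d^{1/5-o(1)}$. For $L\ge d$, the error then exceeds the sub-Gaussian rate by a factor $d^{1/10-o(1)}$. By Example 2, no stochastic gradient method with near-linear memory has sub-Gaussian deviations under a covariance bound alone, even for the objective $E|\theta-X|^2/2$.

### 3.3 Contaminated Gaussian streams

Diakonikolas et al. (2022) gave randomized algorithms with near-linear memory and dimension-free error for contaminated streams. Proposition 1 shows that there is no deterministic counterpart when the contamination may depend on the data.

**Theorem 3** (Contamination). *Let $t,\Delta,p,S$ be as in Proposition 1, let $n\ge d$, and put $\varepsilon=6\sqrt{(\log t)/t}$. For every deterministic $p$-pass, $S$-bit estimator, there are a mean $\mu$ with $|\mu|\le2\Delta$ and an adversary with the following property. After inspecting $n$ i.i.d. observations from $N(\mu,I)$ and replacing at most $\varepsilon n$ of them, the adversary forces $|\hat\mu-\mu|\ge\Delta/4$ with probability at least $1/2$.*

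For any fixed contamination fraction, a deterministic one-pass estimator therefore needs order $d^2$ bits to have bounded error. With near-linear memory its error is at least $d^{1/6-o(1)}$.

## 4. Discussion

We have shown that sub-Gaussian mean estimation is impossible in near-linear memory, and that for $\delta\le e^{-d}$ it requires $d^2$ bits up to the word length. Marginal M-estimation attains this threshold, and restricting it to fragments gives a trade-off below the threshold.

Two quantitative questions are not settled here. First, for $L\ge d$ and $d\le S\le d^2$, the optimal loss relative to the sub-Gaussian rate lies between $(d^2/S)^{1/10}$ and $(d^2/S)^{1/4}$, up to logarithms. The exact exponent is unknown. Second, for $L<d$ the upper and lower bounds on memory do not match. Near-linear memory suffices for $L\lesssim\sqrt d$, by Das et al. (2024), and fails for $L\ge d^\alpha$ with $\alpha>4/5$. The range in between is open. We have also made no attempt to optimize the running time of Algorithm 1, whose net is exponential in $b$.

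## S1. Appendix: Proofs

**Proof of Lemma 1.** A group has at most $nd$ entries. By Chebyshev's inequality, the probability that any of them is truncated is at most $1/64$. Rounding moves a vector by at most $1/(2\sqrt n)\le1/\sqrt k$. A second use of Chebyshev's inequality gives, for each unit vector $u$,
$$
P\big(|\langle u,W_j-\mu_T\rangle|>7/\sqrt k\big)\le\tfrac1{36}+\tfrac1{64}<\tfrac1{16}.
$$
If $|\hat m(u)-\langle u,\mu_T\rangle|>7/\sqrt k$, then at least $32b$ groups have such a deviation. This has probability at most $2^{64b}16^{-32b}=2^{-64b}$.

Outside an event of probability $5^b2^{-64b}\le e^{-40b}$, all the medians indexed by $\mathcal N$ are therefore within $7/\sqrt k$ of their targets. The definition of $Z$ then gives $\max_{u\in\mathcal N}|\langle u,Z-\mu_T\rangle|\le14/\sqrt k$. Finally, $|x|\le2\max_{u\in\mathcal N}|\langle u,x\rangle|$ for every $x$. ∎

**Proof of Theorem 1.**

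*Resources.* Every level satisfies $b\le\ell\le2(d+L)$, and $i_*+1\le C\Lambda$. The hypothesis on $n$ ensures that $k_0\ge n_1/(1024\ell)$ and $k_0\ge1$. It also ensures that the number of observations read at one level is
$$
\sum_{i\le i_*}64b\,J_ik_i\le128\ell\{2k_0+(i_*+1)^2\}\le n_1 .
$$
Each level stores $64b$ group sums, one center and one running sum, all of length at most $b$. Completed fragments occupy $d$ further numbers. All stored numbers are grid points bounded by a polynomial in $n,d,R$, so each takes $O(\Lambda)$ bits. This proves the bound on $S$.

*One level.* In phase $i$, call an epoch good if $|Z_e-\mu_T|\le r_i/8$. Since $28/\sqrt{k_i}\le r_i/8$, Lemma 1 applies. The probability that more than $J_i/16$ epochs are bad is at most
$$
2^{J_i}e^{-40bJ_i/16}\le e^{-bJ_i}\le e^{-(i+1)\ell}.
$$
Suppose that this does not occur and that $|\theta-\mu_T|\le r_i$ at the start of the phase. Good epochs are then not clipped, while every epoch satisfies
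$$|\theta+\psi_{2r_i}(Z_e-\theta)-\mu_T|\le3r_i.$$
The new error is at most
$$
r_i/8+3r_i/16+n^{-1/2}\le r_i/2,
$$
where $n^{-1/2}\le r_i/224$ accounts for rounding. Initially $|\mu_T|\le r_{i_*}$. Induction over the phases shows that, except with probability $2e^{-\ell_j}$,
$$
|\theta_j-\mu_T|\le r_0/2\le C_1\sqrt{\ell_j/n_1}. \tag{S1.1}
$$

*One fragment.* For fragment $f$, let $j$ be the least index such that (S1.1) holds at every level $j'\ge j$, and put $U_f=\ell_j$. Put $U_f=\infty$ if (S1.1) fails at $j_*$.

When $U_f=\ell_j$, the index $j$ passes the test in Step 4. The selected index is thus at most $j$, and the output is within $2C_1\sqrt{\ell_j/n_1}$ of $\theta_j$. Its error is at most $3C_1\sqrt{U_f/n_1}$.

For $j\ge1$, the event $U_f=\ell_j$ requires failure at level $j-1$, so its probability is at most $2e^{-\ell_j/2}$. Since $\ell_0\ge1$,
$$
E\big[e^{U_f/4};U_f<\infty\big]\le e^{\ell_0/4}+2\sum_{j\ge1}e^{-\ell_j/4}\le e^{2\ell_0}.
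$$

*All fragments.* The $U_f$ are independent because the periods are disjoint. Moreover, $F\ell_0\le2(d+L)$, $F\le d$ and $\ell_{j_*}\ge d+L$. Markov's inequality gives
$$
P\Big(\sum_fU_f>24(d+L)\Big)\le2de^{-(d+L)}+e^{-2(d+L)}\le\delta .
$$
On the complementary event, $|\hat\mu_b-\mu|^2\le216\,C_1^2(d+L)/n_1$. This is the stated bound. ∎

**Proof of Lemma 2.** Let $T_\sigma f(x)=Ef(\sigma x+\sqrt{1-\sigma^2}\,Z)$. Borell's (1982) reverse hypercontractive inequality states that, for $f\ge0$, $0<q<s<1$ and $0\le\sigma\le\{(1-s)/(1-q)\}^{1/2}$,
$$\|T_\sigma f\|_{L^q(\gamma_d)}\ge\|f\|_{L^s(\gamma_d)}.$$
Take $s=1/(1+\rho)$, $\sigma^2=1-s$ and $f(x)=h(\sqrt{1+\rho}\,x)$. Then $E_Zh(Z+W)=T_\sigma f(W/\sqrt\rho)$. Letting $q\downarrow0$ gives
$$
E_W\log E_Zh(Z+W)\ge(1+\rho)\log\int h^sg\,d\gamma_d, \tag{S1.2}
$$
where $g$ is the density of $N(0,(1+\rho)I)$ relative to $\gamma_d$. Explicitly,
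$$\log g(y)=-\tfrac d2\log(1+\rho)+\tfrac{\sigma^2}2|y|^2.$$
The integral in (S1.2) equals $\int h^{s-1}g\,d\nu$. By Jensen's inequality, its logarithm is at least
$$
-\sigma^2\,\mathrm{KL}(\nu\|\gamma_d)-\frac d2\log(1+\rho)+\frac{\sigma^2}2\int|y|^2d\nu .
$$
Now use $(1+\rho)\sigma^2=\rho$ and $(1+\rho)\log(1+\rho)\le\rho+\rho^2/2$. ∎

**Proof of Lemma 3.**

*Changing the number of outliers.* Let $\pi_0$ and $\pi$ be the product laws on $\{1,-t\}^m$ under which a coordinate equals $-t$ with probability $t^{-2}$ and $(1+t)^{-1}$, respectively. Under $\pi$ we have $Ea_i=0$, $Ea_i^2=t$ and $Ea_i^4\le t^3$. Hence
$$
E_\pi aa^\top=tI_m,\qquad E_\pi|a|^4\le m^2t^2+mt^3,\qquad \mathrm{KL}(\pi\|\pi_0)\le\frac{m\log t}{t}. \tag{S1.3}
$$
The law $G_v^{\otimes m}$ is that of $Y+av^\top$, with $Y\sim\gamma$ and $a\sim\pi_0$ independent. Jensen's inequality gives
$$
\log G_v^{\otimes m}(A)\ge E_\pi\log\gamma(A-av^\top)-\mathrm{KL}(\pi\|\pi_0). \tag{S1.4}
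$$

*One marginal.* Fix $a$, and put $u_a=a/|a|$ and $\rho_a=\Delta^2|a|^2/d$. Under $\gamma$, the vector $Y^\top u_a$ has law $\gamma_d$ and is independent of $(I-u_au_a^\top)Y$. Its conditional law $\nu_a$ given $Y\in A$ has the bounded density
$$
h_a(y)=\gamma(Y\in A\mid Y^\top u_a=y)/\gamma(A).
$$
Adding $av^\top$ to $Y$ shifts $Y^\top u_a$ by $|a|v\sim N(0,\rho_aI)$ and leaves $(I-u_au_a^\top)Y$ unchanged. Therefore $\gamma(A-av^\top)/\gamma(A)=E_Zh_a(Z+|a|v)$, and Lemma 2 yields
$$
E_v\log\frac{\gamma(A)}{\gamma(A-av^\top)}\le\rho_a\mathrm{KL}(\nu_a\|\gamma_d)+\frac{\Delta^2}{2d}\Big(d|a|^2-E_\gamma\big[|Y^\top a|^2\mid A\big]\Big)+\frac{\Delta^4|a|^4}{4d}. \tag{S1.5}
$$

*Summing the marginals.* We use the geometric Brascamp–Lieb inequality in Gaussian form (Ball (1989); Barthe (1998)). If orthogonal projections $\Pi_j$ and weights $c_j>0$ satisfy $\sum_jc_j\Pi_j=I$, and the $f_j$ are probability densities relative to the standard Gaussian laws on their ranges, then
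$$\int\prod_jf_j(\Pi_jx)^{c_j}\,d\gamma(x)\le1.$$
By (S1.3), this applies to $\Pi_aY=u_au_a^\top Y$ with $c_a=\pi(a)|a|^2/t$. Restricting the integral to $A$ and applying Jensen's inequality, as in Carlen and Cordero-Erausquin (2009), we obtain
$$
1\ge\gamma(A)\,E_\gamma\Big[\prod_ah_a(Y^\top u_a)^{c_a}\,\Big|\,A\Big]\ge\gamma(A)\exp\Big\{\sum_ac_a\mathrm{KL}(\nu_a\|\gamma_d)\Big\}.
$$
It follows that
$$E_\pi\big[\rho_a\mathrm{KL}(\nu_a\|\gamma_d)\big]\le\frac{\Delta^2t}{d}\log\frac1{\gamma(A)}.$$
Average (S1.5) over $\pi$, using (S1.3) for its last two terms, and combine the result with (S1.4). ∎

**Proof of Proposition 1.** The case $N=0$ is trivial. Otherwise put $m=\lfloor d/(\Delta^4t^3)\rfloor$, so that $m\ge d/(2\Delta^4t^3)$. Cut the stream into $B=\lceil N/m\rceil$ consecutive blocks $Y_1,\ldots,Y_B$ of sizes $m_j\le m$.

Let the transcript $\tau$ list the state at the end of every block in every pass. It has at most $2^{pSB}$ values and includes the final state. A given value of $\tau$ occurs exactly when each block, in each pass, takes the recorded entering state to the recorded leaving state. The inputs producing $\tau$ thus form a product set $A_1(\tau)\times\cdots\times A_B(\tau)$.

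Write $P_0(\tau)=\prod_j\gamma(A_j(\tau))$. By data processing,
$$
\mathrm{KL}(Q_0\|Q_v)\le\sum_{\tau:P_0(\tau)>0}P_0(\tau)\sum_{j=1}^B\log\frac{\gamma(A_j(\tau))}{G_v^{\otimes m_j}(A_j(\tau))}.
$$
Take the expectation over $v$ and apply Lemma 3 to each summand. The four terms of that lemma contribute as follows.

1. The first terms sum to $N(\log t)/t$.

2. The average of $\sum_j\log\{1/\gamma(A_j(\tau))\}$ is the entropy of $\tau$, which is at most $pSB$. The second terms therefore contribute at most
$$
\frac{\Delta^2t}{d}\,pS\Big(\frac Nm+1\Big)\le\frac{d}{\Delta^4t^4}\Big(\frac{2\Delta^4t^3N}{d}+1\Big)\le\frac{2N}t+\frac d{t^4}.
$$

3. The third terms sum to at most $N\Delta^4(mt^2+t^3)/(4d)\le N/(2t)$.

4. By the product structure, the conditional law of $Y_j$ given $\tau$ is $\gamma(\cdot\mid A_j(\tau))$. Since $E\|Y_j\|_F^2=m_jd$, the fourth terms average to zero.

The total is at most $N(\log t+5/2)/t+d/t^4$. Since $\log t\ge5/2$, the claim follows. ∎

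**A testing step.** The next two theorems use the following consequence of a divergence bound. Let $\mathbb P_0$ and $\mathbb P_v$ be laws with $E_v\mathrm{KL}(\mathbb P_0\|\mathbb P_v)\le\beta$, where $v\sim N(0,\Delta^2I/d)$ and $d\ge16^4$.

By Chebyshev's inequality, $\Delta/2\le|v|\le2\Delta$ with probability at least $1/2$. Some $v$ in this range therefore has $\mathrm{KL}(\mathbb P_0\|\mathbb P_v)\le2\beta$. For any event $\mathcal E$, data processing gives
$$\mathrm{KL}(\mathbb P_0\|\mathbb P_v)\ge\mathbb P_0(\mathcal E)\log\{1/\mathbb P_v(\mathcal E)\}-\log2.$$
For this $v$, it follows that
$$
\mathbb P_0(\mathcal E)\ge\tfrac12\quad\Longrightarrow\quad\log\frac1{\mathbb P_v(\mathcal E)}\le4\beta+\log4. \tag{S1.6}
$$

**Proof of Theorem 2.** Take $\Delta=1$ and
$$q=\frac{tL}{32\,n\log t}\le1.$$
Let $X_i=\xi_iY_i/(3\sqrt q)$, where the $\xi_i$ are i.i.d. Bernoulli$(q)$ indicators independent of the $Y_i$. Denote the law of $X_i$ by $P_0$ when $Y_i\sim\gamma_d$, and by $P_v$ when $Y_i\sim G_v$.

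Clearly $P_0\in\mathcal P_d(1)$, with mean zero. For $1/2\le|v|\le2$,
$$
E_{P_v}XX^\top=\tfrac19\{I+(2-t^{-2})vv^\top\}\preceq I,\qquad \mu_v=\frac{\sqrt q}3(1-t^{-1}-t^{-2})\,v .
$$
Thus $P_v\in\mathcal P_d(1)$ and $|\mu_v|\ge\sqrt q/12$.

Condition on the seed and on $\xi=(\xi_1,\ldots,\xi_n)$, whose joint law does not depend on the hypothesis. Updates at times with $\xi_i=0$ are then fixed maps of the state and can be absorbed into neighboring updates. The estimator becomes a deterministic $p$-pass, $S$-bit algorithm reading $N=\sum_i\xi_i$ of the vectors $Y_i$.

Let $\mathbb P_0$ and $\mathbb P_v$ be the joint laws of the seed, $\xi$ and the final state. The chain rule, Proposition 1 and $EN=nq$ give
$$
E_v\mathrm{KL}(\mathbb P_0\|\mathbb P_v)\le\frac{2nq\log t}{t}+\frac d{t^4}\le\frac L{16}+\frac L{t^3}\le\frac L8 .
$$

Let $\mathcal E=\{|\hat\mu|<\sqrt q/24\}$. If $\mathbb P_0(\mathcal E)<1/2$, then under $P_0$ the error is at least $\sqrt q/24$ with probability greater than $1/2>\delta$.

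Otherwise (S1.6) provides $v$ with $1/2\le|v|\le2$ and
$$\log\{1/\mathbb P_v(\mathcal E)\}\le L/2+\log4<L,$$
where we used $L\ge d/t\ge t^3$. Hence $\mathbb P_v(\mathcal E)>\delta$. On $\mathcal E$ we have $|\hat\mu-\mu_v|>\sqrt q/24$. The theorem follows because $24\sqrt{32}<136$. ∎

**Proof of Corollary 1.** The chosen $t$ satisfies $t\ge16$ and $t\ge d/L$. Since $\log t\le\log10^6+2\log(2\kappa)$, it also satisfies $t/\log t>136^2\kappa$. The error level in Theorem 2 is therefore larger than $K\sqrt{(d+L)/n}$, and $pS\le d^2/t^5$ would contradict (2.1).

In case (i), $\kappa\le2K^2$, so $t$ is bounded in terms of $K$. In case (ii), $t=d^{1-\alpha+o(1)}$. In both cases $t^4\le d$ for large $d$, and the stated bounds follow. ∎

**Proof of Theorem 3.** Let $\mathcal E$ be the set of inputs on which $|\hat\mu|<\Delta/4$. If $\gamma_d^{\otimes n}(\mathcal E)<1/2$, take $\mu=0$ and no contamination.

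Otherwise apply Proposition 1 and (S1.6). Since $n\ge d\ge t^4$, they give $v$ with $\Delta/2\le|v|\le2\Delta$ and
$$
\log\frac1{G_v^{\otimes n}(\mathcal E)}\le\frac{8n\log t}t+\frac{4d}{t^4}+\log4\le\frac{9n\log t}{t}.
$$

Marton's (1986) inequality states that a product law $P$ on $n$ factors and any law $Q$ can be coupled so that the expected number of differing factors is at most $\{n\,\mathrm{KL}(Q\|P)/2\}^{1/2}$. Apply it to $P=G_v^{\otimes n}$ and $Q=P(\cdot\mid\mathcal E)$, for which $\mathrm{KL}(Q\|P)=\log\{1/P(\mathcal E)\}$.

By (3.1), $N(v,I)^{\otimes n}$ can be coupled with $P$ so that at most $n/t^2$ observations differ in expectation. Composing the two couplings turns a clean sample from $N(v,I)$ into an element of $\mathcal E$. The expected number of replacements is at most
$$
n\sqrt{\frac{9\log t}{2t}}+\frac n{t^2}\le\frac{\varepsilon n}2 .
$$

The adversary samples from this coupling given the clean data, and makes the replacements whenever there are at most $\varepsilon n$ of them. By Markov's inequality, this happens with probability at least $1/2$. In that case $|\hat\mu|<\Delta/4$, so $|\hat\mu-v|>\Delta/4$. ∎

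## References

Aden-Ali, I., Cherapanamjeri, Y., Høgsgaard, M. M., Larsen, K. G. and Zhivotovskiy, N. (2026). Phase transitions in heavy-tailed mean estimation under $\ell_p$ norms. arXiv:2611.20176.

Ball, K. (1989). Volumes of sections of cubes and related problems. In *Geometric Aspects of Functional Analysis*. Springer.

Barthe, F. (1998). On a reverse form of the Brascamp–Lieb inequality. *Invent. Math.* 134.

Borell, C. (1982). Positivity improving operators and hypercontractivity. *Math. Z.* 180.

Braverman, M., Garg, A., Ma, T., Nguyen, H. L. and Woodruff, D. P. (2016). Communication lower bounds for statistical estimation problems via a distributed data processing inequality. *STOC*.

Carlen, E. A. and Cordero-Erausquin, D. (2009). Subadditivity of the entropy and its relation to Brascamp–Lieb type inequalities. *Geom. Funct. Anal.* 19.

Catoni, O. (2012). Challenging the empirical mean and empirical variance: a deviation study. *Ann. Inst. H. Poincaré Probab. Statist.* 48.

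Catoni, O. and Giulini, I. (2018). Dimension-free PAC-Bayesian bounds for the estimation of the mean of a random vector. arXiv:1802.04308.

Chakrabarti, A. and Regev, O. (2012). An optimal lower bound on the communication complexity of gap-Hamming-distance. *SIAM J. Comput.* 41.

Cherapanamjeri, Y., Flammarion, N. and Bartlett, P. L. (2019). Fast mean estimation with sub-Gaussian rates. *COLT*.

Das, A., Nagaraj, D., Pal, S., Suggala, A. and Varshney, P. (2024). Near-optimal streaming heavy-tailed statistical estimation with clipped SGD. *NeurIPS*.

Depersin, J. and Lecué, G. (2022). Robust sub-Gaussian estimation of a mean vector in nearly linear time. *Ann. Statist.* 50.

Devroye, L., Lerasle, M., Lugosi, G. and Oliveira, R. I. (2016). Sub-Gaussian mean estimators. *Ann. Statist.* 44.

Diakonikolas, I., Kane, D. M., Pensia, A. and Pittas, T. (2022). Streaming algorithms for high-dimensional robust statistics. *ICML*.

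Diakonikolas, I., Kane, D. M. and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. *FOCS*.

Gupta, S., Hopkins, S. B. and Price, E. (2024). Beyond Catoni: sharper rates for heavy-tailed and robust mean estimation. *COLT*.

Hopkins, S. B. (2020). Mean estimation with sub-Gaussian rates in polynomial time. *Ann. Statist.* 48.

Joly, E., Lugosi, G. and Oliveira, R. I. (2017). On the estimation of the mean of a random vector. *Electron. J. Statist.* 11.

Karimireddy, S. P., He, L. and Jaggi, M. (2021). Learning from history for Byzantine robust optimization. *ICML*.

Liu, J., van Handel, R. and Verdú, S. (2020). Second-order converses via reverse hypercontractivity. *Math. Stat. Learn.* 2.

Lugosi, G. and Mendelson, S. (2019). Sub-Gaussian estimators of the mean of a random vector. *Ann. Statist.* 47.

Marton, K. (1986). A simple proof of the blowing-up lemma. *IEEE Trans. Inform. Theory* 32.

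Park, Y., Chen, X. and Simpson, D. G. (2020). Robust inference for partially observed functional response data. arXiv:2002.08560.

Raz, R. (2016). Fast learning requires good memory: a time-space lower bound for parity learning. *FOCS*.

Sharan, V., Sidford, A. and Valiant, G. (2019). Memory-sample tradeoffs for linear regression with small error. *STOC*.

Tsai, C.-P., Prasad, A., Balakrishnan, S. and Ravikumar, P. (2022). Heavy-tailed streaming statistical estimation. *AISTATS*.
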